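\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mfN}{\mathfrak{N}}
\newcommand{\mfT}{\mathfrak{T}}
\newcommand{\Mb}{\overline{\mathfrak{M}}}
\newcommand{\Sbar}{\overline{\mathfrak{S}}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

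\begin{document}

\title[The Kleinian nature of $p$-adic Teichm\"uller uniformization]{The Kleinian nature of the \\ $p$-adic Teichm\"uller uniformization \\ of algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, near every totally degenerate curve, the $p$-adic Teichm\"uller uniformization of S. Mochizuki and the Kleinian uniformization of B. Maskit are given by the same power series. These series have coefficients in $\Z[\frac12]$ and do not depend on the odd prime $p$. Mochizuki's canonical coordinates are the horocyclic coordinates of I. Kra, and the canonical Frobenius lifting raises them to the $p$-th power. Using the shape of the Maskit slice, we deduce that for $p\geq5$ the canonical liftings of hyperbolic curves and their Frobenius conjugates satisfy no common algebraic relation. Thus, unlike Serre-Tate theory, $p$-adic Teichm\"uller theory has no modular equations. In the opposite direction, we show that the accessory parameters of the Maskit uniformization are algebraic modulo every odd prime power.
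\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{}
This paper compares two theories of uniformization of hyperbolic curves, one complex analytic and one $p$-adic. They share a language, due to R. C. Gunning (cf.~\cite{Gu}). A presentation of a Riemann surface as the quotient of a plane domain by a group of M\"obius transformations gives a projective structure on the surface. A projective structure is in turn the same as an {\it indigenous bundle}, i.e., a flat $\PGL_2$-torsor with a Borel reduction transverse to the connection. This notion makes sense over any base. A theory of uniformization may therefore be viewed as a rule which selects an indigenous bundle on each curve, together with distinguished coordinates on the moduli space.

We fix a hyperbolic type $(g,r)$ with $n:=3g-3+r>0$ and write $\Mb$ for the moduli stack of $r$-pointed stable curves of genus $g$. A {\it totally degenerate} curve is one built from three-pointed projective lines. It is determined by its dual graph $\mcG$, which is trivalent and has $n$ edges.

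\subsection{}
We first recall the complex theory. Simultaneous uniformization selects an indigenous bundle on each marked Riemann surface once a second surface has been fixed. When the second surface is totally degenerate, the result is the {\it Maskit uniformization} (cf.~\cite{Ma}), by Kleinian groups in which all the curves of a pants decomposition are parabolic. I. Kra (cf.~\cite{Kr}) parametrized these groups by {\it horocyclic coordinates} $\mu_e$, one for each edge $e$ of $\mcG$. They embed Teichm\"uller space in $\C^n$, and the image is called the {\it Maskit slice}. The functions
\[ t_e=\exp(\pi i\mu_e) \]
are analytic coordinates on $\Mb$ at the totally degenerate curve.

\subsection{}
Let $p$ be an odd prime. In his $p$-adic Teichm\"uller theory (cf.~\cite{Mzk1}; \cite{Mzk2}), S. Mochizuki constructed a $p$-adic formal stack $\mfN_p$ \'etale over $\Mb$, a canonical Frobenius lifting $\Phi_{\mfN}$ on $\mfN_p$, and a canonical indigenous bundle $\mcP_{\mfN}$ on the universal curve over $\mfN_p$. These give canonical liftings of curves to Witt vectors and canonical multiplicative coordinates at each totally degenerate curve. The pair $(\Phi_{\mfN},\mcP_{\mfN})$ is obtained by successive approximation modulo powers of $p$. The construction gives no formula for it and no relation between different primes.

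The theory was modeled on the complex one, including its coordinates of degeneration (cf.~\cite{Mzk1}, Introduction, \S\,1), and later work has extended the parallel. G. Lan, M. Sheng, Y. Yang, and K. Zuo gave a counterpart of uniformization by Higgs bundles (cf.~\cite{LSYZ}). Y. Wakabayashi proved counterparts of S. Kawai's symplectic theorem \cite{Ka}, first for dormant indigenous bundles (cf.~\cite{Wak1}) and then for $\mcP_{\mfN}$ (cf.~\cite{Wak2}). To our knowledge, the relation between the two uniformizations of the moduli space has remained an analogy. We ask {\it whether they are two completions of one object}.

\subsection{}
Our first result says that they are. Put $R:=\Z[\frac12]$, let $X_0$ be the totally degenerate curve over $R$ with dual graph $\mcG$, and let $A:=R[[t]]$, where $t=(t_e)_e$.

\begin{intthm}\label{tA}
There exist a universal deformation $X$ of $X_0$ over $A$ and an indigenous bundle $\mcP$ on $X/A$ with the following properties.
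\begin{itemize}
\item[(i)] Over $\C$, the pair $(X,\mcP)$ is the Taylor expansion of the Maskit uniformization in the coordinates $t_e=\exp(\pi i\mu_e)$.
\item[(ii)] For every odd prime $p$, the reduction of $(X,\mcP)$ modulo $(p,t)$ is a point of $\mfN_p$, with completed local ring $\Z_p[[t]]$. Over this ring,
\[ \mcP_{\mfN}\cong\mcP \qquad\text{and}\qquad \Phi_{\mfN}^*(t_e)=t_e^{\,p}\quad\text{for all } e. \]
Up to $(p-1)$-st roots of unity, the $t_e$ are the only local equations of the boundary branches with this property.
\end{itemize}
\end{intthm}

In particular, Mochizuki's canonical coordinates at $X_0$ are defined over $\Z[\frac12]$, are independent of $p$, and converge over $\C$. The canonical Frobenius liftings for the various primes act on the single ring $A$, where they commute.

Let $\mfN_{p,\mcG}$ be the connected component of $\mfN_p$ containing the point in (ii). It dominates $\Mb\otimes\F_p$, and a function on it is determined by its expansion in $t$. Theorem~\ref{tA} therefore lets us apply complex analysis to canonical liftings of {\it smooth} curves. Recall that the Serre-Tate canonical lifting of an ordinary elliptic curve and its Frobenius conjugate satisfy the modular equation of level $p$. Our second result shows that hyperbolic curves admit no such equation. Put $W:=W(\overline{\F}_p)$ and denote its Frobenius automorphism by $\sigma$.

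\begin{intthm}\label{tB}
Let $p\geq5$ and $m\geq0$. Let $Y$ run through the canonical liftings to $W$ of the smooth curves classified by the $\overline{\F}_p$-points of $\mfN_{p,\mcG}$. Then the tuples
\[ (Y,\,Y^{\sigma},\,\dots,\,Y^{\sigma^m}) \]
are Zariski dense in $\Mb^{\,m+1}\otimes W[\frac1p]$. For $p=3$, the same holds with $\sigma^2$ in place of $\sigma$.
\end{intthm}

Hence, for every odd $p$, the canonical Frobenius lifting is not a branch of an algebraic correspondence. Mochizuki had shown that the moduli stack of smooth curves has no nontrivial {\it finite \'etale} correspondences in characteristic $0$ when $2g-2+r\geq3$ (cf.~\cite{Mzk3}). Theorem~\ref{tB} excludes algebraic relations of every dimension, with any ramification.

The Appendix gives three further applications of Theorem~\ref{tA}. The accessory parameters of the Maskit uniformization are algebraic modulo every odd prime power. The exponentiated Riemann map of the classical Maskit slice has coefficients in $\Z[\frac12]$. Finally, the complex and $p$-adic Lagrangian properties near $X_0$ come from one identity over $\Z[\frac12]$.

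\subsection{}
We obtain $(X,\mcP)$ by gluing copies of the $\lambda$-line, with the indigenous bundle of the Legendre family, along the Tate parameters at the cusps. Over $\C$ this is Kra's plumbing. Formal plumbing over $\Z$, with M\"obius coordinates at the nodes, is due to Y. Ihara and H. Nakamura \cite{IN}; see also \cite{Ic}. The gluing of indigenous bundles on the curve $X_0$ itself appears in \cite{Mzk1}. The new observation is that, with Tate parameters, the crystalline Frobenius of the Legendre family glues as well, to all orders in $t$ and $p$. We make no assertion about components of $\mfN_p$ which contain no totally degenerate curve.

\section{Preliminaries}

This section fixes notation and states the results that we quote.

\subsection{Curves and indigenous bundles}\label{sInd}
All rings are algebras over $R=\Z[\frac12]$. A pointed stable curve $Y/S$ and its base carry their standard log structures. We write $D$ for the divisor of marked points, $\omega$ for the sheaf of relative logarithmic $1$-forms, and $\mcT$ for its dual. Let $B\subseteq\PGL_2$ be the upper triangular subgroup.

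An {\bf indigenous bundle} on $Y/S$ is a $\PGL_2$-torsor with a logarithmic $S$-connection and a $B$-reduction, subject to two conditions. First, in a local trivialization of the $B$-reduction, the connection is
\begin{equation}\label{eConn}
d+\begin{pmatrix} b&a\\ c&-b\end{pmatrix}\theta
\end{equation}
with $\theta$ a generator of $\omega$ and $c$ a unit. Second, the residues at the marked points are nilpotent. Indigenous bundles have no nontrivial automorphisms. They form a torsor $\Sbar\to\Mb$ under the rank $n$ vector bundle with fibers $H^0(Y,\omega^{\otimes2}(-D))$ (cf.~\cite{Mzk1}, Chap.\,I, \S\,2).

For a local parameter $z$, we denote by $\mcP^{\mathrm{std}}(z)$ the trivial torsor with its standard $B$-reduction and the connection
\[ d+N\,\frac{dz}{z},\qquad N:=\begin{pmatrix}0&0\\1&0\end{pmatrix}. \]
The completed local ring of a stack at a point always means the universal deformation ring of that point.

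\subsection{Patching}\label{sPatch}
Let $C$ be a noetherian ring, $f\in C$ a nonzerodivisor, and $\widehat C$ the $f$-adic completion. The category of vector bundles over $C$ is equivalent to the category of pairs of vector bundles over $C[\frac1f]$ and $\widehat C$ with an identification over $\widehat C[\frac1f]$ (cf.~\cite{BL}). A $\PGL_2$-torsor is the same as an Azumaya algebra of rank $4$, and a $B$-reduction is a subalgebra which is locally the algebra of upper triangular matrices. Hence torsors, reductions, and their isomorphisms can be patched in the same way. So can connections, since the regularity of a section may be tested over $C[\frac1f]$ and $\widehat C$.

\subsection{Renormalized Frobenius pull-back}\label{sRen}
We recall a construction from \cite{Mzk1}, Chap.\,III, \S\,2. Let $\Lambda$ be a $p$-adically complete, $p$-torsion-free ring with a logarithmic Frobenius lifting $\Phi$. Let $\mcQ$ be an indigenous bundle on a curve $Y/\Lambda$. Locally on the $p$-adic completion of $Y$, choose a trivialization as in (\ref{eConn}) and a logarithmic lifting $\phi$ of the absolute Frobenius lying over $\Phi$. Then $\phi^*\theta=p\eta$ for a unique form $\eta$. Put
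\[ \delta:=\diag(1,p). \]
Pulling back (\ref{eConn}) by $\phi$ and changing the frame by $\delta$ gives the connection
\begin{equation}\label{eRen}
d+\begin{pmatrix} p\,\phi^*b&p^2\phi^*a\\ \phi^*c&-p\,\phi^*b\end{pmatrix}\eta .
\end{equation}
If the trivialization is changed, the pull-back changes by an upper triangular matrix. If $\phi$ is changed, it changes by the Taylor isomorphism of the connection, which is the identity modulo $p$. Both kinds of transition matrices $M$ remain integral and invertible under $M\mapsto\delta^{-1}M\delta$. Thus the connections (\ref{eRen}) glue to a flat $\PGL_2$-torsor
\[ \F_\Phi^*(\mcQ), \]
the {\bf renormalized Frobenius pull-back}. We call $\mcQ$ {\bf $\Phi$-invariant} if $\F^*_\Phi(\mcQ)\cong\mcQ$ as flat torsors.

The construction commutes with changes of the base $(\Lambda,\Phi)$. It also commutes with restriction to open subsets, to formal neighborhoods of nodes and marked points, and to the $p$-adic completions of the punctured formal neighborhoods. On each of these it may be computed with any lifting $\phi$. All the identifications involved are Taylor isomorphisms, so they are compatible with one another.

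\subsection{The $p$-adic Teichm\"uller uniformization}\label{sMoch}
An indigenous bundle $\mcQ$ in characteristic $p$ is {\bf nilpotent} if its $p$-curvature $\mcT^{\otimes p}\to\mathrm{ad}(\mcQ)$ is nilpotent. The quotient of $\mathrm{ad}(\mcQ)$ by the adjoint bundle of the $B$-reduction is $\mcT$, so the $p$-curvature induces a map $H\colon\mcT^{\otimes p}\to\mcT$. Over a perfect field, $\mcQ$ is {\bf ordinary} if $\xi\mapsto H(\xi^{\otimes p})$ induces a bijection of $H^1(Y,\mcT)$.

The ordinary locus is open in the stack of nilpotent indigenous bundles, and it is \'etale over $\Mb\otimes\F_p$ (cf.~\cite{Mzk1}, Chap.\,II, \S\S\,2--3). We denote by $\mfN_p$ its unique lifting to a $p$-adic formal stack \'etale over $\Mb$.

\begin{thm}[Mochizuki; cf.~\cite{Mzk1}, Chap.\,III, Theorem 2.8 and \S\,3]\label{tMoch}
\leavevmode
\begin{itemize}
\item[(i)] There is a unique pair consisting of a logarithmic Frobenius lifting $\Phi_{\mfN}$ on $\mfN_p$ and a $\Phi_{\mfN}$-invariant indigenous bundle $\mcP_{\mfN}$ on the universal curve which lifts the tautological one.
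\item[(ii)] Let $k$ be an algebraically closed field of characteristic $p$, and let $y_0\in\mfN_p(k)$ classify a smooth pointed curve $Y_0$ with an indigenous bundle $\mcQ_0$. Up to isomorphism, $(Y_0,\mcQ_0)$ has exactly one lifting $(Y,\mcQ)$ to $W(k)$ for which $\mcQ$ is $\sigma$-invariant. It is the fiber of $\mcP_{\mfN}$ at the unique lifting $y\in\mfN_p(W(k))$ of $y_0$ satisfying $\Phi_{\mfN}\circ y=y\circ\sigma$.
\end{itemize}
\end{thm}

The curve $Y$ in (ii) is called the {\bf canonical lifting}.

\subsection{The Maskit uniformization}\label{sKra}
Put $U:=\Spec R[\lambda,\frac1{\lambda(1-\lambda)}]$. The modular function
\begin{equation}\label{eLambda}
\lambda=16z\prod_{k\geq1}\Big(\frac{1+z^{2k}}{1+z^{2k-1}}\Big)^8,\qquad z=\exp(\pi i\tau),
\end{equation}
identifies $U(\C)$ with the quotient of the upper half-plane by $\Gamma(2)$. As $16$ is a unit of $R$, it also gives $R[[\lambda]]=R[[z]]$.

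Let $\mcG$ be a connected trivalent graph with first Betti number $g$ and $r$ numbered legs. For each vertex $v$ take a copy $U_v$ of $U$, and match its three cusps with the half-edges at $v$. For each half-edge $h$, choose an automorphism of $U$ carrying $0$ to the corresponding cusp and use it to transport $z$. This gives a parameter $z_h$ at that cusp. (The other choice replaces $z_h$ by $-z_h$.) The curve $X_0$ is obtained from the compactifications of the $U_v$ by identifying the two cusps of each edge and marking the cusps of the legs.

An element of $\mathrm{PSL}_2(\Z)$ which is not a translation moves the half-plane $\im\tau>1$ off itself. Hence the discs $|z_h|<\exp(-\pi)$ are embedded and pairwise disjoint. Put
\[ \Delta:=\{t\in\C^n : |t_e|<\exp(-2\pi)\text{ for all }e\}. \]
For $t\in\Delta$ and each edge $e=\{h,h'\}$, remove the discs $|z_h|\leq\exp(\pi)|t_e|$ and $|z_{h'}|\leq\exp(\pi)|t_e|$, and attach the neck
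\[ \{(z_h,z_{h'}) : |z_h|,|z_{h'}|<\exp(-\pi),\ \ z_hz_{h'}=t_e\}. \]
This defines a holomorphic family $\mcX\to\Delta$ of pointed stable curves. On a neck, $\log z_h+\log z_{h'}$ is constant. So the projective structures defined by $\tau$ on the $U_v(\C)$ glue to a projective structure on each smooth fiber.

Let $\mfT$ be the Teichm\"uller space of a surface $\Sigma$ of type $(g,r)$, with a pants decomposition dual to $\mcG$.

\begin{thm}[Maskit, Kra; cf.~\cite{Ma}; \cite{Kr}; see also \cite{MS}]\label{tKra}
Each $y\in\mfT$ is the quotient of a simply connected invariant component of the domain of discontinuity of a geometrically finite Kleinian group $\Gamma_y$, unique up to conjugacy, in which the punctures and the pants curves are parabolic. There is a holomorphic embedding $\mu=(\mu_e)_e\colon\mfT\to\C^n$, with all $\im\mu_e>0$, which has the following properties.
\begin{itemize}
\item[(i)] For each $y$ and $e$, the group $\Gamma_y$ can be conjugated so that it contains $\Gamma(2)$ and the half-planes $\im\zeta<0$ and $\im\zeta>\im\mu_e(y)$ are components of its domain of discontinuity.
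\item[(ii)] Every point of $\C^n$ whose coordinates have sufficiently large imaginary parts is of the form $\mu(y)$. For such $y$, the surface with the projective structure given by $\Gamma_y$ is the fiber of $\mcX$ at $t=(\exp(\pi i\mu_e(y)))_e$ with the projective structure defined above.
\end{itemize}
\end{thm}

Conventions for $\mu_e$ in the literature differ by integers, which corresponds to the choice of signs of the $z_h$.

\section{The Legendre Indigenous Bundle}

Here we collect the classical facts about three-pointed lines that will be glued.

\subsection{}
Let $E/U$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$, and put $\mathcal H:=H^1_{\mathrm{dR}}(E/U)$. Denote by $\mcP_U$ the associated $\PGL_2$-torsor, with the Gauss-Manin connection and the $B$-reduction given by the Hodge line. The scheme $U$ is \'etale over the moduli stack of elliptic curves, so the Kodaira-Spencer map is an isomorphism. Thus $\mcP_U$ satisfies the condition (\ref{eConn}). Over $\C$, it is the projective structure given by the period ratio $\tau$.

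\begin{prop}\label{pLeg}
At each cusp of $U$, with parameter $z$ as in \S\,\ref{sKra}, there is an isomorphism
\[ \beta\colon\mcP_U|_{R((z))}\xrightarrow{\ \sim\ }\mcP^{\mathrm{std}}(z) \]
which respects connections and $B$-reductions and converges over $\C$. For each odd $p$, there is an isomorphism of flat torsors
\[ \alpha_p\colon\F^*_{\mathrm{id}}(\mcP_U)\xrightarrow{\ \sim\ }\mcP_U \]
over the $p$-adic completion of $U$. At each cusp, $\alpha_p$ is the identity when expressed by means of $\beta$ and the Frobenius lifting $z\mapsto z^p$.
\end{prop}

\begin{proof}
Let $\phi$ be a local Frobenius lifting on $U$, and let $F\colon\phi^*\mathcal H\to\mathcal H$ be the crystalline Frobenius. It is horizontal and compatible with Taylor isomorphisms. It carries the pull-back of the Hodge line into $p\mathcal H$, and its determinant is $p$ times a unit. In a basis whose first vector spans the Hodge line, the matrix $p^{-1}F\delta$ is therefore integral with unit determinant. These matrices define $\alpha_p$.

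Let $\gamma$ be one of the six automorphisms of $U$ which permute the cusps. \'Etale locally, $\gamma^*E$ and $E$ are isomorphic by a map which permutes the points of order two as $\gamma$ prescribes, and this map is unique up to sign. Since $-1$ acts on $\mathcal H$ by a scalar, $\mcP_U$ and $\alpha_p$ are equivariant under $\gamma$. It thus suffices to treat the cusp $\lambda=0$.

By (\ref{eLambda}), the curve $E$ over $R((z))$ has the same $j$-invariant as the Tate curve with parameter $q=z^2$. Both $j$ and $j-1728$ are units in $R((z))$, so the isomorphisms between the two curves form a $\{\pm1\}$-torsor. As before, we may compute $\mcP_U$ and $\alpha_p$ with the Tate curve.

The de Rham cohomology of the Tate curve has a basis $\omega_{\mathrm{can}},\eta_{\mathrm{can}}$, convergent for $0<|q|<1$, such that $\omega_{\mathrm{can}}$ spans the Hodge line and
\[ \nabla\omega_{\mathrm{can}}=\eta_{\mathrm{can}}\frac{dq}{q},\qquad\nabla\eta_{\mathrm{can}}=0 \]
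(cf.~\cite{Kz}, Appendix 1). The basis $(\omega_{\mathrm{can}},2\eta_{\mathrm{can}})$ gives $\beta$.

For $\phi^*q=q^p$, the map $F$ is induced by the isogeny $\mathrm{Tate}(q)\to\mathrm{Tate}(q^p)$ which comes from the $p$-th power map of $\mathbb G_m$ (cf.~\cite{Kz}, Appendix 2). Hence $F(\phi^*\omega_{\mathrm{can}})=p\,\omega_{\mathrm{can}}$. Applying $\nabla$ gives $F(\phi^*\eta_{\mathrm{can}})=\eta_{\mathrm{can}}$. So $F=\diag(p,1)$ and $p^{-1}F\delta=1$.
\end{proof}

\section{Arithmetic Plumbing}

We now construct the pair $(X,\mcP)$ of Theorem~\ref{tA}.

\subsection{}\label{sCurve}
Fix $m\geq0$ and put $A_m:=A/(t)^{m+1}$, a finite free $R$-module. For each half-edge $h$, put $K_h:=A_m((z_h))$. Let $x$ denote a leg or an edge of $\mcG$, and also the corresponding section of $X_0$. We define a homomorphism $O_x\to K_x$ as follows.
\begin{itemize}
\item If $x$ is a leg $h$, then $O_x:=A_m[[z_h]]$ and $K_x:=K_h$.
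\item If $x$ is an edge $e=\{h,h'\}$, then
\[ O_x:=A_m[[z_h,z_{h'}]]/(z_hz_{h'}-t_e),\qquad K_x:=K_h\times K_{h'}. \]
The map sends $z_h$ to $(z_h,t_e/z_{h'})$ and $z_{h'}$ to $(t_e/z_h,z_{h'})$. It is well defined because $t_e$ is nilpotent.
\end{itemize}
Let $V_x\subseteq X_0$ be the union of $x$ and the one or two curves $U_v$ adjacent to $x$. The $V_x$ form an affine open covering of $X_0$. Put $L_x:=\mcO(V_x\setminus x)\otimes_RA_m$. Laurent expansion gives a map $L_x\to K_x$, and we set
\[ C_x:=L_x\times_{K_x}O_x. \]

\begin{lemma}\label{lFlat}
The $A_m$-algebra $C_x$ is a flat lifting of $\mcO(V_x)$, compatible with change of $m$. It contains a nonzerodivisor $f$ such that $C_x[\frac1f]=L_x$, the $f$-adic completion of $C_x$ is $O_x$, and $O_x[\frac1f]=K_x$. The same holds modulo any power of an odd prime.
\end{lemma}

\begin{proof}
Consider the sequence
\[ 0\longrightarrow C_x\longrightarrow L_x\oplus O_x\longrightarrow K_x\longrightarrow0. \]
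For $m=0$ it is exact, with $C_x=\mcO(V_x)$. Indeed, a function on $U$ can be given arbitrary polar parts and constant terms at two of the three cusps. For general $m$, the last map is then surjective because $(t)$ is nilpotent. The modules $L_x$, $O_x$, and $K_x$ are flat over $A_m$. Hence $C_x$ is flat, and the sequence stays exact after any base change.

There is a function on $V_x$ which vanishes to order one along each branch of $x$ and nowhere else. In suitable coordinates it is $\lambda$ on each component, or $\lambda(1-\lambda)$ if $x$ is a loop. Let $f\in C_x$ be a lifting. By flatness, $f$ is a nonzerodivisor, also modulo prime powers. Each of the three asserted equalities is given by a map of flat $A_m$-modules which is an isomorphism modulo $(t)$. Such a map is an isomorphism.
\end{proof}

Gluing the schemes $\Spec C_x$ along the $U_v\otimes A_m$ gives a pointed stable curve $X_m$ over $A_m$. Its marked points are $z_h=0$ for the legs $h$. Since $\omega$ is ample, the system $(X_m)_m$ comes from a pointed stable curve
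\[ X\longrightarrow\Spec A. \]

Over each residue field of $R$, the universal deformation ring of $X_0$ is a power series ring in $n$ variables $s_e$, where the node $e$ has equation $uv=s_e$ (cf.~\cite{DM}, \S\,1; \cite{Kn}). In $X$ this node has equation $z_hz_{h'}=t_e$, so the classifying map sends $s_e$ to a unit multiple of $t_e$. Thus $X$ is a universal deformation of $X_0$.

\subsection{}\label{sBundle}
On $U_v\otimes A_m$ take the pull-back of $\mcP_U$. For a leg $h$, take $\mcP^{\mathrm{std}}(z_h)$ over $O_h$ and identify it with $\mcP_U$ over $K_h$ by $\beta$.

For an edge $e=\{h,h'\}$, single out $h$ and take $\mcP^{\mathrm{std}}(z_h)$ over $O_e$. Over $K_h$, identify it with $\mcP_U$ by $\beta$. Over $K_{h'}$ we have $dz_h/z_h=-dz_{h'}/z_{h'}$. The element
\[ J:=\diag(1,-1)\in B(R) \]
satisfies $J^{-1}NJ=-N$, so it identifies $\mcP^{\mathrm{std}}(z_h)$ with $\mcP^{\mathrm{std}}(z_{h'})$. We then use $\beta$ at the cusp $h'$.

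By \S\,\ref{sPatch} and Lemma~\ref{lFlat}, these data define a flat torsor with $B$-reduction on $X_m$. It is indigenous, because the conditions of \S\,\ref{sInd} hold on each piece. The construction is compatible with change of $m$. By the Grothendieck existence theorem, it defines an indigenous bundle $\mcP$ on $X/A$.

\section{Proof of Theorem A}

We treat the complex place first and then the odd primes.

\subsection{}
The identifications of \S\,\ref{sBundle} are holomorphic. They define a holomorphic indigenous bundle on $\mcX/\Delta$, which gives the projective structure of \S\,\ref{sKra} on each smooth fiber. By Theorem~\ref{tKra} (ii), it is enough to identify this family modulo $(t)^{m+1}$ with $(X_m,\mcP)\otimes\C$.

Let $\mcX_m$ be the restriction of $\mcX$ to $A_m\otimes\C$. Away from the special points it is the union of the analytic spaces attached to the $U_v\otimes A_m$. At a node it is given by the convergent elements of $O_e$, formed over $\C$. Let $\varphi\in C_e$, and write its image in $O_e$ as
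\[ \sum_{k\geq0}a_kz_h^k+\sum_{k>0}b_kz_{h'}^k. \]
The $a_k$ are Laurent coefficients of $\varphi$ in $K_h$, and the $b_k$ are Laurent coefficients of $\varphi$ in $K_{h'}$. Both Laurent series converge, because $\varphi$ is rational in $\lambda$ and (\ref{eLambda}) converges. So $\varphi$ is holomorphic on $\mcX_m$ at the node. The same is clear at a marked point.

We obtain a morphism $\mcX_m\to(X_m\otimes\C)^{\mathrm{an}}$ which is the identity modulo $(t)$. By flatness it is an isomorphism. Since $\beta$ converges, the same argument applies to sections of the two Azumaya algebras and identifies the indigenous bundles. This proves assertion (i).

\subsection{}
Fix an odd prime $p$. Put $A_{p}^{\wedge}:=\Z_p[[t]]$, and let $\Phi_p$ be its logarithmic Frobenius lifting $t_e\mapsto t_e^p$. Until the end of this section, $(X,\mcP)$ is considered over $A_p^\wedge$.

\begin{prop}\label{pInv}
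The indigenous bundle $\mcP$ is $\Phi_p$-invariant.
\end{prop}

\begin{proof}
The lifting $\Phi_p$ preserves $(t)^{m+1}$. We first work over $A_m\otimes\Z_p$ and complete all rings $p$-adically.

On $U_v\otimes A_m$, compute $\F^*_{\Phi_p}(\mcP)$ with the product of $\Phi_p$ and a Frobenius lifting of $U_v$. The result is the pull-back of $\F^*_{\mathrm{id}}(\mcP_U)$. So $\alpha_p$ gives an isomorphism $\F^*_{\Phi_p}(\mcP)\to\mcP$ there.

On $O_x$, use the lifting which raises each parameter $z_h$ to the $p$-th power. For an edge this lies over $\Phi_p$, because
\[ z_h^p\,z_{h'}^p=t_e^p. \]
It multiplies $dz_h/z_h$ by $p$. By (\ref{eRen}), the renormalized pull-back of $\mcP^{\mathrm{std}}(z_h)$ is $\mcP^{\mathrm{std}}(z_h)$ itself. We take the identity as our isomorphism over $O_x$.

We must check that these isomorphisms agree over $K_x$. The lifting on $O_x$ extends to each factor $K_h$ as the product of $\Phi_p$ and $z_h\mapsto z_h^p$. For this lifting, $\alpha_p$ is the identity in the frame $\beta$, by Proposition~\ref{pLeg}. This settles the legs and the chosen half of each edge. On the other half the two frames differ by $J$. The corresponding frames of the renormalized pull-back differ by
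\[ \delta^{-1}\phi^*(J)\,\delta=J. \]
So the isomorphisms agree there too.

By \S\,\ref{sPatch}, we get an isomorphism $\F^*_{\Phi_p}(\mcP)\cong\mcP$ on $X_m\otimes\Z/p^k\Z$, compatibly for all $m$ and $k$. As $X$ is proper, the Grothendieck existence theorem gives an isomorphism over $A_p^\wedge$.
\end{proof}

\subsection{}
The next lemma produces the required point of $\mfN_p$. Its second half is known (cf.~\cite{Mzk1}, Chap.\,II, \S\,3), and we include the short proof.

\begin{lemma}\label{lOrd}
The reduction of $\mcP$ modulo $p$ is nilpotent, and its reduction modulo $(p,t)$ is ordinary.
\end{lemma}

\begin{proof}
Modulo $p$, the matrix in (\ref{eRen}) is strictly lower triangular, and so is the $p$-curvature. The first assertion now follows from Proposition~\ref{pInv}.

On each component of the normalization of $X_0\otimes\F_p$, the sheaf $\mcT$ has degree $-1$ and hence no cohomology. The normalization sequence gives
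\[ H^1(X_0\otimes\F_p,\mcT)\cong\bigoplus_e\mcT|_e, \]
compatibly with the map $\xi\mapsto H(\xi^{\otimes p})$. It remains to see that $H$ does not vanish at any node. The $p$-curvature of $\mcP^{\mathrm{std}}(z)$ on $z\partial_z$ is, up to sign,
\[ (z\partial_z+N)^p-(z\partial_z+N)=-N. \]
This does not lie in the Lie algebra of $B$, as required.
\end{proof}

The ordinary locus is open, so $\mcP$ defines a morphism $\Spec\F_p[[t]]\to\mfN_p$. By \'etaleness, this lifts uniquely to a morphism $\Spf A_p^\wedge\to\mfN_p$ over the classifying morphism of $X$. Since $X$ is a universal deformation, $A_p^\wedge$ is the completed local ring of $\mfN_p$ at the resulting $\F_p$-point. The pair $(\Phi_{\mfN},\mcP_{\mfN})$ therefore induces a Frobenius lifting $\Phi'$ of $A_p^\wedge$ and a $\Phi'$-invariant indigenous bundle $\mcP'$ on $X$, with $\mcP'\equiv\mcP$ modulo $p$.

\subsection{}
We show that $(\Phi',\mcP')=(\Phi_p,\mcP)$. Let $k$ be an algebraic closure of the fraction field of $\F_p[[t]]$. By the universal property of Witt vectors, the map $A_p^\wedge\to k$ has liftings
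\[ \iota,\iota'\colon A_p^\wedge\to W(k)\quad\text{with}\quad\sigma\circ\iota=\iota\circ\Phi_p,\qquad\sigma\circ\iota'=\iota'\circ\Phi'. \]
They are injective, since they are injective modulo $p$. The curve $X_k$ is smooth, and $\mcP_k$ is nilpotent and ordinary. The base change of $(X,\mcP)$ by $\iota$ and the base change of $(X,\mcP')$ by $\iota'$ are both $\sigma$-invariant liftings of $(X_k,\mcP_k)$. By Theorem~\ref{tMoch} (ii), they are isomorphic as liftings.

We claim that $\iota=\iota'$. Suppose that they agree modulo $p^j$, where $j\geq1$. Their difference modulo $p^{j+1}$ is given by a derivation $\partial\colon\F_p[[t]]\to k$. The two liftings of $X_k$ are isomorphic and have no infinitesimal automorphisms, so the Kodaira-Spencer class of $\partial$ is zero. The $t_e$ form a $p$-basis of $\F_p[[t]]$, so $\partial$ is a $k$-linear combination of the $\partial/\partial t_e$. These derivations give a basis of the tangent space of $\Mb$ at the closed point of $\Spec\F_p[[t]]$, hence also at its generic point. Thus $\partial=0$, and the claim follows by induction.

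We conclude that $\iota\circ\Phi'=\sigma\circ\iota=\iota\circ\Phi_p$, whence $\Phi'=\Phi_p$. The difference $\mcP'-\mcP$ lies in the free $A_p^\wedge$-module $H^0(X,\omega^{\otimes2}(-D))$ and vanishes after the injective base change $\iota$. Hence $\mcP'\cong\mcP$.

Finally, let $u$ be a unit with $\Phi_p(ut_e)=(ut_e)^p$, so that $u(t^p)=u(t)^p$. Its constant term is a $(p-1)$-st root of unity, and we may divide by it. If then $u\neq1$, let $u_d$ be the nonzero homogeneous part of $u-1$ of least degree $d$. Comparing the terms of degree $d$ gives $pu_d=0$, a contradiction. This completes the proof of Theorem~\ref{tA}.

\section{Proof of Theorem B}

By Theorem~\ref{tA}, the canonical Frobenius lifting is the dilation $\mu\mapsto p\mu$ of horocyclic coordinates. We shall use the fact that this dilation moves the whole Maskit slice deep into the plumbing region.

\subsection{}
Let $\overline M$ be the coarse moduli space of $\Mb$, and let $\mathrm{pr}\colon\mfT\to\overline M(\C)$ be the natural map. We regard $t_e=\exp(\pi i\mu_e)$ as a holomorphic function on $\mfT$. The following estimate is standard (cf.~\cite{Kr}).

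\begin{lemma}\label{lBound}
We have $|t_e|\leq\exp(-\pi/2)$ on $\mfT$.
\end{lemma}

\begin{proof}
Normalize $\Gamma_y$ as in Theorem~\ref{tKra} (i), and put $s:=\im\mu_e(y)$. The element $\zeta\mapsto\zeta/(2\zeta+1)$ of $\Gamma(2)$ maps the component $\im\zeta>s$ to a disc of diameter $1/(4s)$, tangent to the real axis from above. Distinct components are disjoint, so $1/(4s)\leq s$. Hence $s\geq\frac12$.
\end{proof}

\subsection{}
Next we show that bounded holomorphic functions on $\mfT$ are linearly disjoint from rational functions on $\overline M$. The device of taking a supremum over the deck group comes from the theory of Liouville coverings (cf.~\cite{LS}; \cite{Li}).

\begin{lemma}\label{lLiou}
Let $v_1,\dots,v_l$ be rational functions on $\overline M_\C$, linearly independent over $\C$. Let $a_1,\dots,a_l$ be bounded holomorphic functions on $\mfT$ with $\sum_ka_k\cdot(v_k\circ\mathrm{pr})=0$. Then all the $a_k$ vanish.
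\end{lemma}

\begin{proof}
Put $a:=(a_1,\dots,a_l)$ and
\[ \psi(y):=\sup_\gamma\|a(\gamma y)\|^2, \]
where $\gamma$ runs through the pure mapping class group and the norm is Euclidean. The maps $a\circ\gamma$ are uniformly bounded, hence locally equicontinuous. So $\psi$ is a bounded continuous plurisubharmonic function. It descends to a smooth connected quasi-projective variety, namely a moduli space of curves with level structure. A bounded plurisubharmonic function on such a variety extends to a smooth compactification and is therefore constant. Let $c$ be the value of $\psi$.

Fix $y_0\in\mfT$, and choose $\gamma_j$ with $\|a(\gamma_jy_0)\|^2\to c$. By Montel's theorem, we may assume that $a\circ\gamma_j$ converges locally uniformly to a holomorphic map $a^\infty$. Then $\|a^\infty\|^2\leq c$, with equality at $y_0$. By the maximum principle for the Euclidean norm, $a^\infty$ is constant.

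The functions $v_k\circ\mathrm{pr}$ are invariant under each $\gamma_j$, so the given relation holds for $a\circ\gamma_j$. In the limit, $\sum_ka_k^\infty v_k=0$. Linear independence gives $a^\infty=0$. Hence $c=0$ and $a=0$.
\end{proof}

\subsection{}
Let $\kappa\colon\Delta\to\overline M(\C)$ classify the family $\mcX$. For a rational function $f$ on $\overline M_\C$ which is regular at $[X_0]$, we write $f(t)$ for the Taylor series of $f\circ\kappa$. We abbreviate $(t_e^b)_e$ to $t^b$.

\begin{prop}\label{pIndep}
Let $b\geq5$ be an integer. Let $f_1,\dots,f_n$ be algebraically independent rational functions on $\overline M_\C$, regular at $[X_0]$. Then the power series
\[ f_k(t^{b^j})\qquad(1\leq k\leq n,\ \ 0\leq j\leq m) \]
are algebraically independent over $\C$, for every $m$.
\end{prop}

\begin{proof}
We use induction on $m$, starting with the empty case $m=-1$. Write a polynomial relation in multi-index notation as
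\begin{equation}\label{eRel}
\sum_Ia_I(t)\,f(t)^I=0,
\end{equation}
where $a_I$ is the value of a polynomial $F_I$ at the series $f_k(t^{b^j})$ with $j\geq1$.

Each $f_k\circ\kappa$ is meromorphic on the polydisc $\Delta$. So there is a holomorphic function $u\neq0$ on $\Delta$ such that all the $u\cdot(f_k\circ\kappa)$ are holomorphic. For large $d$, the functions
\[ \widetilde a_I(t):=a_I(t)\prod_{j=1}^mu(t^{b^j})^d \]
are then holomorphic on the polydisc of radius $\exp(-2\pi/b)$. Since $b>4$, this radius exceeds $\exp(-\pi/2)$. By Lemma~\ref{lBound}, each $\widetilde a_I(t)$ defines a {\it bounded} holomorphic function on all of $\mfT$.

By Theorem~\ref{tKra} (ii), we have $\kappa\circ t=\mathrm{pr}$ on a nonempty open subset of $\mfT$. There (\ref{eRel}) gives
\[ \sum_I\widetilde a_I(t)\cdot(f^I\circ\mathrm{pr})=0. \]
As $\mfT$ is connected, this holds identically. The monomials $f^I$ are linearly independent, so Lemma~\ref{lLiou} shows that each $\widetilde a_I(t)$ vanishes on $\mfT$. The image of $t\colon\mfT\to\C^n$ is open, so each series $a_I$ is zero. The induction hypothesis, in the variables $t^b$, now gives $F_I=0$ for all $I$.
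\end{proof}

\subsection{}
We can now prove Theorem~\ref{tB}. Put $\epsilon:=1$ if $p\geq5$ and $\epsilon:=2$ if $p=3$. Then $b:=p^\epsilon\geq5$. Choose an affine open subscheme $V$ of $\overline M\otimes\Z_{(p)}$ containing $[X_0\otimes\F_p]$, and choose $f_1,\dots,f_n\in\mcO(V)$ algebraically independent over $\Q$. Let $\mfN'$ be the inverse image of $V$ in $\mfN_{p,\mcG}$. It is stable under $\Phi_{\mfN}$, which is the identity on the underlying topological space.

Suppose that the tuples in Theorem~\ref{tB} are not Zariski dense. Their closure then has dimension less than $n(m+1)$. So there is a nonzero polynomial $F$ over $W$, in $n(m+1)$ variables, such that
\[ F\big((\sigma^{\epsilon j}f_k(Y))_{k,j}\big)=0 \]
for every smooth canonical lifting $Y$ arising from $\mfN'(\overline{\F}_p)$. By Theorem~\ref{tMoch} (ii), this means that the function
\[ \Theta:=F\big(((\Phi_{\mfN}^{\epsilon j})^*f_k)_{k,j}\big) \]
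on $\mfN'\,\widehat\otimes\,W$ vanishes at the corresponding $W$-points.

It follows that $\Theta=0$. Otherwise, on some affine \'etale chart we could divide $\Theta$ by the largest power of $p$ dividing it and reduce modulo $p$. The result would be a nonzero function on a smooth $\overline{\F}_p$-scheme which vanishes at every closed point of a dense open subset, namely the locus of smooth curves. This is impossible.

Now expand $\Theta$ at the totally degenerate point. By Theorem~\ref{tA} (ii),
\[ F\big((f_k(t^{b^j}))_{k,j}\big)=0\quad\text{in }W[[t]], \]
where $f_k(t)\in\Z_{(p)}[[t]]$ is the value of $f_k$ on $X$. By Theorem~\ref{tA} (i), these are the series of Proposition~\ref{pIndep}. They have rational coefficients, so a linear dependence among their monomials over $W[\frac1p]$ implies one over $\Q$. This contradicts Proposition~\ref{pIndep}, and Theorem~\ref{tB} is proved.

\section{Appendix: Applications of Theorem A}

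\subsection{}
Let $V$ be an affine scheme, \'etale over $\Mb\otimes R$, with an $R$-point above $[X_0]$ cut out by \'etale coordinates $x=(x_1,\dots,x_n)$. Suppose that $\Sbar|_V$ is identified with $V\times\mathbb A^n$. The Maskit uniformization is then described by $n$ convergent series $c_k(x)$, its {\it accessory parameters}. For example, in type $(0,4)$ one may take for $x$ the cross-ratio, and $c_1$ is the accessory parameter of a Heun equation with four parabolic points.

\begin{cor}
The series $c_k(x)$ have coefficients in $\Z[\frac12]$. For every odd prime $p$ and every $l\geq1$, their reductions modulo $p^l$ are algebraic, i.e., they lie in the henselization of $(\Z/p^l\Z)[x]$ at $(p,x)$.
\end{cor}

\begin{proof}
Since $X$ is a universal deformation, $A=R[[x]]$. By Theorem~\ref{tA} (i), the $c_k$ are the coordinates of $\mcP$, so they lie in $A$. By Theorem~\ref{tA} (ii), they are also the expansions of the coordinates of $\mcP_{\mfN}$. Modulo $p^l$, these are regular functions on a scheme \'etale over $V\otimes\Z/p^l\Z$, expanded at an $\F_p$-point.
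\end{proof}

\subsection{}
Let $(g,r)=(1,1)$. Identify $\mfT$ with the upper half-plane by the period $\tau$ of the torus, normalized so that the pants curve has period $1$. Then $\tau\mapsto\mu(\tau)$ is the Riemann map of the classical Maskit slice.

\begin{cor}
With $q=\exp(2\pi i\tau)$, we have $\exp(\pi i\mu(\tau))\in q\cdot\Z[\frac12][[q]]^\times$.
\end{cor}

\begin{proof}
The function $1/j$ is a local coordinate on $\Mb\otimes R$ along the boundary, so $1/j(X)\in t\cdot R[[t]]^\times$. Also $1/j\in q\cdot\Z[[q]]^\times$. Solving for $t$ in terms of $q$ and applying Theorem~\ref{tA} (i) gives the assertion.
\end{proof}

\subsection{}
Let $r=0$. Over the locus of smooth curves, $\Sbar$ carries a symplectic form $\omega^{\PGL}$ defined over $R$. Over $\C$, it is a constant multiple of the pull-back by monodromy of the cup product form of W. Goldman (cf.~\cite{Wak1}, \S\,4.2; \cite{Go}). Let $s$ be the classifying morphism of $(X,\mcP)$ over $A[(\prod_et_e)^{-1}]$.

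\begin{cor}
The $2$-form $s^*\omega^{\PGL}$, expanded in the $dt_e\wedge dt_{e'}$, is zero. Consequently, for every odd $p$, the section defined by $\mcP_{\mfN}$ over the smooth locus of $\mfN_{p,\mcG}$ is Lagrangian.
\end{cor}

\begin{proof}
By Theorem~\ref{tA} (i), the first assertion may be checked on the smooth fibers of $\mcX$. On each pair of pants, the monodromy is independent of $t$ up to conjugacy. Hence the class in $H^1(\Sigma,\mathrm{ad})$ of any tangent vector restricts to zero on every pair of pants. It is then represented by a closed form supported in any prescribed system of annuli isotopic to the pants curves. For two tangent vectors we may choose disjoint systems of annuli, so their cup product is zero.

The second assertion follows from Theorem~\ref{tA} (ii), since a form on the smooth connected formal stack $\mfN_{p,\mcG}$, meromorphic along the boundary, is determined by its expansion in $t$.
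\end{proof}

For $p>3$, the last assertion was proved on all of $\mfN_p$ by a crystalline method in \cite{Wak2}. The proof above shows that on $\mfN_{p,\mcG}$ it is the same identity as its complex counterpart.

\begin{thebibliography}{LSYZ}

\bibitem[BL]{BL} A. Beauville and Y. Laszlo, Un lemme de descente, {\it C. R. Acad. Sci. Paris S\'er. I} {\bf 320} (1995), 335--340.

\bibitem[DM]{DM} P. Deligne and D. Mumford, The irreducibility of the space of curves of given genus, {\it Publ. Math. IH\'ES} {\bf 36} (1969), 75--109.

\bibitem[Go]{Go} W. Goldman, The symplectic nature of fundamental groups of surfaces, {\it Adv. Math.} {\bf 54} (1984), 200--225.

\bibitem[Gu]{Gu} R. C. Gunning, Special coordinate coverings of Riemann surfaces, {\it Math. Ann.} {\bf 170} (1967), 67--86.

\bibitem[Ic]{Ic} T. Ichikawa, Generalized Tate curve and integral Teichm\"uller modular forms, {\it Amer. J. Math.} {\bf 122} (2000), 1139--1174.

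\bibitem[IN]{IN} Y. Ihara and H. Nakamura, On deformation of maximally degenerate stable marked curves and Oda's problem, {\it J. Reine Angew. Math.} {\bf 487} (1997), 125--151.

\bibitem[Kz]{Kz} N. M. Katz, $p$-adic properties of modular schemes and modular forms, in {\it Modular Functions of One Variable III}, Lecture Notes in Math. {\bf 350}, Springer (1973), 69--190.

\bibitem[Ka]{Ka} S. Kawai, The symplectic nature of the space of projective connections on Riemann surfaces, {\it Math. Ann.} {\bf 305} (1996), 161--182.

\bibitem[Kn]{Kn} F. Knudsen, The projectivity of the moduli space of stable curves II, {\it Math. Scand.} {\bf 52} (1983), 161--199.

\bibitem[Kr]{Kr} I. Kra, Horocyclic coordinates for Riemann surfaces and moduli spaces. I. Teichm\"uller and Riemann spaces of Kleinian groups, {\it J. Amer. Math. Soc.} {\bf 3} (1990), 499--578.

\bibitem[LSYZ]{LSYZ} G. Lan, M. Sheng, Y. Yang, and K. Zuo, Uniformization of $p$-adic curves via Higgs-de Rham flows, {\it J. Reine Angew. Math.} {\bf 747} (2019), 63--108.

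\bibitem[Li]{Li} V. Ya. Lin, Liouville coverings of complex spaces, and amenable groups, {\it Math. USSR-Sb.} {\bf 60} (1988), 197--216.

\bibitem[LS]{LS} T. Lyons and D. Sullivan, Function theory, random paths and covering spaces, {\it J. Differential Geom.} {\bf 19} (1984), 299--323.

\bibitem[MS]{MS} S. Maloni and C. Series, Top terms of polynomial traces in Kra's plumbing construction, {\it Algebr. Geom. Topol.} {\bf 10} (2010), 1565--1607.

\bibitem[Ma]{Ma} B. Maskit, Moduli of marked Riemann surfaces, {\it Bull. Amer. Math. Soc.} {\bf 80} (1974), 773--777.

\bibitem[Mzk1]{Mzk1} S. Mochizuki, A theory of ordinary $p$-adic curves, {\it Publ. RIMS} {\bf 32} (1996), 957--1151.

\bibitem[Mzk2]{Mzk2} S. Mochizuki, {\it Foundations of $p$-adic Teichm\"uller Theory}, AMS/IP Studies in Advanced Mathematics {\bf 11} (1999).

\bibitem[Mzk3]{Mzk3} S. Mochizuki, Correspondences on a hyperbolic curve, {\it J. Pure Appl. Algebra} {\bf 131} (1998), 227--244.

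\bibitem[Wak1]{Wak1} Y. Wakabayashi, The symplectic nature of the space of dormant indigenous bundles on algebraic curves, arXiv preprint (2014).

\bibitem[Wak2]{Wak2} Y. Wakabayashi, Symplectic geometry of $p$-adic Teichm\"uller uniformization for ordinary nilpotent indigenous bundles, arXiv:1905.03368.

\end{thebibliography}

\end{document}
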